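\documentclass[reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Wloc}{W_{\mathrm{loc}}}
\DeclareMathOperator{\interior}{int}

\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Thm]{Definition}
\newtheorem{Remark}[Thm]{Remark}

\title[Conjugate points on closed geodesics]{From curve shortening to conjugate points\\ on closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed Riemannian surface has no conjugate points as soon as its closed geodesics have none, and in particular as soon as every closed geodesic is a shortest loop in its free homotopy class. No genericity is assumed. When the fundamental group is infinite, we show that a single pair of conjugate points, on a geodesic that need not be closed, forces the existence of at least $aT^2$ primitive closed geodesics of length at most $T$ and Morse index at least $aT$, for some $a>0$ and all large $T$. The proofs combine Poincar\'e recurrence with the Morse theory of the curve shortening flow.
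\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A loop on a Riemannian surface evolves by the curve shortening flow when its velocity equals its curvature vector. Thanks to the work of Gage and Hamilton \cite{GH86}, Grayson \cite{Gra89}, and Angenent \cite{Ang90,Ang91}, this evolution can replace the classical anti-gradient flows of the calculus of variations. It also has a property that those flows lack: the number of intersections of the loop with a given closed geodesic never increases. On this basis, Angenent \cite{Ang05} built a Morse theory for the loops of a prescribed flat knot type. Alves and Mazzucchelli \cite{AM24} recently used it to prove forcing theorems that hold for every Riemannian metric. Their scheme is to fix a closed geodesic, to show that the space of loops intersecting it in a prescribed way is homologically non-trivial, and to conclude that this space contains a new closed geodesic.

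In this article we bring this scheme to a problem in which no closed geodesic is given: deciding whether the closed geodesics of a surface can detect its conjugate points. The next three subsections describe the results.

\subsection{Conjugate points and closed geodesics}

All surfaces are connected and all metrics are smooth. Closed geodesics are non-constant, and iterates count as closed geodesics. Two of them are \emph{geometrically distinct} when their images differ. A closed geodesic \emph{has conjugate points} when the corresponding periodic geodesic $\R\to M$ does.

On a closed Riemannian manifold without conjugate points, every closed geodesic is a shortest loop in its free homotopy class \cite[Lemma~2.1]{CS86}. Our first result establishes the converse in dimension two, and it does so under a weaker, infinitesimal hypothesis.

\begin{MainThm}\label{mt:detect}
For a closed Riemannian surface $(M,g)$, the following conditions are equivalent:
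\begin{itemize}
\item[(i)] $g$ has no conjugate points;
\item[(ii)] every closed geodesic is a shortest loop in its free homotopy class;
\item[(iii)] no closed geodesic has conjugate points.
\end{itemize}
\end{MainThm}

The passage from closed geodesics to arbitrary ones is the last step in Klingenberg's proof that Anosov geodesic flows have no conjugate points \cite{Kli74}, whose gaps were recently filled by Assouline and Mazzucchelli \cite{AsM26}. There the step is immediate, because the periodic orbits are dense. For a general metric, the geodesics with conjugate points form an open invariant subset of the unit tangent bundle, and there is no evident reason for such a set to contain a periodic orbit. A closing lemma does not help, since it changes the metric.

To the best of our knowledge, the problem was open for surfaces apart from two further cases. On the 2-torus, condition (ii) yields a foliation by closed geodesics in each primitive homotopy class, and such metrics are flat by a theorem of Innami \cite{Inn86}. On any closed surface, Contreras and Mazzucchelli \cite{CM24} proved that a $C^2$-generic metric is either Anosov or has an elliptic closed geodesic, which gives Theorem~\ref{mt:detect} for such metrics.

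\subsection{Forced existence of unstable closed geodesics}

Theorem~\ref{mt:detect} is trivial for no obvious reason on surfaces of positive genus, where the topology of the loop space does not require any closed geodesic of positive Morse index. We derive it from the following forcing theorem, which provides many of them.

\begin{MainThm}\label{mt:growth}
Let $(M,g)$ be a closed Riemannian surface with infinite fundamental group, and assume that $g$ has conjugate points. Then there exist $a>0$ and a loop $\beta$ in $M$ with the following properties.
\begin{itemize}
\item[(i)] For all large $T$, there are at least $aT^2$ geometrically distinct primitive closed geodesics of length at most $T$ and Morse index at least $aT$.
\item[(ii)] For all large integers $q$, the free homotopy class of $\beta^q$ contains at least $aq$ geometrically distinct closed geodesics.
\end{itemize}
\end{MainThm}

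The round sphere, whose primitive closed geodesics all have index one, shows that the assumption on the fundamental group is needed. Together with Hopf's theorem \cite{Hop48}, Theorem~\ref{mt:growth} gives the following rigidity statement.

\begin{Cor}
A closed Riemannian surface with infinite fundamental group has no conjugate points provided that either the Morse indices of its primitive closed geodesics are bounded, or the number of geometrically distinct closed geodesics in a free homotopy class is bounded independently of the class. In particular, every non-flat 2-torus has primitive closed geodesics of arbitrarily large Morse index.\hfill\qed
\end{Cor}

Earlier results in this spirit start from a closed geodesic. Bangert and Klingenberg \cite{BK83} obtained infinitely many closed geodesics from a homologically visible one that is not a global minimizer and whose iterates have index zero. The forcing theorems of Alves and Mazzucchelli \cite{AM24} start from contractible simple closed geodesics. Quadratic growth of the total number of closed geodesics was established by Albach \cite{Alb25} on the 2-sphere. In positive genus the total number is known to grow at least this fast, because of the minimizers, and the content of Theorem~\ref{mt:growth} is that it counts unstable closed geodesics.

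\subsection{Satellites in an annulus}

The closed geodesics of Theorem~\ref{mt:growth} are found in an annulus inside a covering space of $M$, by means of our last result. We write $L$ for the length and $\ind$ for the Morse index.

\begin{MainThm}\label{mt:annulus}
Let $A$ be a compact Riemannian annulus with geodesic boundary, and $\zeta\subset\interior(A)$ a non-contractible simple closed geodesic that is longer than each boundary component. Then there exists $\rho>0$ with the following property. For all positive integers $p,q$ with $p/q<\rho$, there is a closed geodesic $\gamma_{p,q}$ in $A$ that is homotopic to $\zeta^q$, crosses $\zeta$ exactly $2p$ times per period, and satisfies
\[
L(\gamma_{p,q})<qL(\zeta),\qquad \ind(\gamma_{p,q})\geq 2p-1.
\]
\end{MainThm}

The $\gamma_{p,q}$ are analogous to the satellites of Angenent \cite[Theorem~1.1]{Ang05}, whose existence depends on the rotation number of the linearized flow along $\zeta$. We cannot assume anything on this number: our $\zeta$ may be degenerate and without conjugate points. We use instead the fact that an iterate of $\zeta$ can be undercut by loops that switch a few times between the two shorter boundary curves, an idea that goes back to Bangert and Klingenberg \cite{BK83,Ban93}.

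The proof of Theorem~\ref{mt:annulus} follows the scheme of \cite{AM24}, with one change. The relevant flat knot type contains $\zeta^q$ in its closure, so it is not primitive in the sense of that paper, and we do not compute its local homology with a model metric. We detect its topology through a degree argument based on the Sturm--Hurwitz theorem. A similar interplay between intersection numbers and Fourier modes appears in the work of Angenent and Fiedler \cite{AF88} on parabolic equations on the circle.

To produce the annulus, we observe that a recurrent geodesic with conjugate points must cross itself when it returns near its initial vector. If we cut it at two such crossings, we obtain a compact barrier with a local minimizer of the length on each side, and $\zeta$ is a mountain pass between the two. Shortening loops in the complement of a union of geodesic arcs is a known device, see Bangert \cite{Ban81}, Angenent \cite{Ang08}, Glasmachers and Knieper \cite{GK10}, and Petrunin \cite{Pet26}. What we add is the construction of such a barrier from an arbitrary pair of conjugate points.

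\begin{Remark}
Our methods are two-dimensional, and we do not know whether Theorem~\ref{mt:detect} holds in higher dimension. We also make no claim that the closed geodesics of Theorem~\ref{mt:growth} pass near the given conjugate points.
\end{Remark}

\subsection{Organization of the paper}
Section~\ref{s:prelim} collects what we need about the curve shortening flow and the Morse index. In Section~\ref{s:Morse} we prove Theorem~\ref{mt:annulus}. In Section~\ref{s:webs} we construct the annulus, and in Section~\ref{s:proofs} we deduce Theorems~\ref{mt:growth} and~\ref{mt:detect}.

\section{Preliminaries}\label{s:prelim}

\subsection{Curve shortening flow}
Let $A$ be a compact Riemannian annulus with geodesic boundary. We denote by $\Omega=\Omega(A)$ the space of non-contractible smooth embedded circles in $\interior(A)$, with the $C^\infty$ topology.

\begin{Thm}[Grayson \cite{Gra89}, Angenent \cite{Ang88,Ang90,Ang91}]\label{t:csf}$ $
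\begin{itemize}
\item[(i)] The curve shortening flow is a continuous semi-flow $\phi^t$ on $\Omega$, defined for all $t\geq0$. Closed geodesics are stationary, and any other $\eta\in\Omega$ satisfies $L(\phi^t(\eta))<L(\eta)$ for all $t>0$.
\item[(ii)] For each $\eta\in\Omega$ there is a sequence $t_n\to\infty$ such that $\phi^{t_n}(\eta)$ converges smoothly to a non-contractible simple closed geodesic in $A$.
\item[(iii)] If $\eta\in\Omega$ meets a simple closed geodesic $\zeta$ in finitely many points, then $z(t):=\#(\phi^t(\eta)\cap\zeta)$ is non-increasing on $[0,\infty)$. If $\phi^{t_0}(\eta)$ is tangent to $\zeta$ for some $t_0>0$, then $z(t)<z(0)$ for all $t>t_0$.\hfill\qed
\end{itemize}
\end{Thm}

To reduce to the setting of the references, extend $A$ to a closed Riemannian surface. By the maximum principle, the orbit of $\eta\in\Omega$ never reaches $\partial A$, and therefore it cannot shrink to a point. A closed geodesic that is a $C^1$-limit of loops in $\Omega$ winds once around $A$ and has no transverse self-intersection, so it is simple. We will often use that two geometrically distinct geodesics can only meet transversely.

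\subsection{The Morse index}
Let $\gamma$ be a unit-speed closed geodesic on an orientable surface with Gaussian curvature $K$. Its Jacobi operator $\JJ u=-u''-(K\circ\gamma)u$ acts on $L(\gamma)$-periodic functions. The eigenvalues of $\JJ$, repeated with multiplicity, satisfy
\begin{equation}\label{e:spectrum}
\lambda_0<\lambda_1\leq\lambda_2<\lambda_3\leq\lambda_4<\dots,
\end{equation}
see \cite[Chapter~8]{CL55}. The index $\ind(\gamma)$ is the number of negative eigenvalues, and $\gamma$ is \emph{non-degenerate} when $\ker\JJ=0$. On any surface, $\ind(\gamma)$ is the index of the second variation of the length on normal vector fields.

\begin{Lemma}\label{l:index}$ $
\begin{itemize}
\item[(i)] On an orientable surface, let $g_n\to g$ smoothly, and let $\gamma_n$ be closed geodesics of $g_n$ converging smoothly to $\gamma$. If $\ind(\gamma_n)\geq2p\geq2$ for all $n$, then $\ind(\gamma)\geq2p-1$.
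\item[(ii)] On any surface, $\ind(\gamma^m)\leq m(\ind(\gamma)+1)$.
\item[(iii)] On any surface, a closed geodesic has conjugate points if and only if one of its iterates has positive index.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) By continuity of the eigenvalues, $\lambda_{2p-1}(\gamma)\leq0$. Hence $\lambda_{2p-2}(\gamma)<0$ by \eqref{e:spectrum}.

(ii) The normal fields along $\gamma^m$ that vanish at the multiples of $L(\gamma)$ form a subspace of codimension $m$. On it, the second variation is a direct sum of $m$ forms of index at most $\ind(\gamma)$.

(iii) By the Morse index theorem, there are conjugate points if and only if some compactly supported normal field along $\gamma:\R\to M$ has negative second variation. Such a field defines a field along a high iterate. Conversely, a periodic field with negative second variation gives a compactly supported one if we repeat it many times and cut it off at both ends.
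\end{proof}

\subsection{Unstable sets}\label{ss:unstable}
Let $\gamma\in\Omega$ be a non-degenerate closed geodesic. We identify the loops near $\gamma$ with functions $u$ on $\gamma$ by means of the normal exponential map. The flow then becomes a quasilinear parabolic equation
\[
\partial_tu=P(s,u,u')\,u''+Q(s,u,u'),
\]
whose linearization at $u=0$ is $\partial_tu=-\JJ u$. Let $\UU$ be the set of smooth $u$ with $\|u\|_{C^{2,1/2}}\leq r$, where $r>0$ is small. By non-degeneracy, $\gamma$ is the only closed geodesic in $\UU$. Let $\Wloc(\gamma)$ be the set of values at time $0$ of the solutions $(-\infty,0]\to\UU$, and set
\[
W(\gamma):=\bigcup_{t\geq0}\phi^t(\Wloc(\gamma))=\bigcup_{m\geq1}\phi^m(\Wloc(\gamma)),
\]
where $m$ ranges over the integers. The following is a version of the unstable manifold theorem.

\begin{Lemma}\label{l:unstable}
If $r$ is small enough, the following points hold.
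\begin{itemize}
\item[(i)] If $u_n:[-T_n,0]\to\UU$ are solutions and $T_n\to\infty$, then a subsequence of $u_n(0)$ converges smoothly to an element of $\Wloc(\gamma)$. In particular, $\Wloc(\gamma)$ is compact in $\Omega$.
\item[(ii)] For each $m\geq1$, the set $\phi^m(\Wloc(\gamma))$ is the image of a subset of $\R^{\ind(\gamma)}$ under a map that is continuous with values in $\Omega$ and locally Lipschitz for the Hausdorff distance.
\end{itemize}
\end{Lemma}

\begin{proof}
Point (i) follows from the interior Schauder estimates and the Arzel\`a--Ascoli theorem.

For (ii), let $u,v:(-\infty,0]\to\UU$ be solutions. Their difference $w$ satisfies
\[
\partial_tw=-\JJ w+a_2w''+a_1w'+a_0w,
\]
where $\|a_2\|_{C^1}+\|a_1\|_{C^0}+\|a_0\|_{C^0}=O(r)$. Split $w=w_++w_-$ according to the positive and negative eigenspaces of $\JJ$, and set $E:=\|w_+\|_{L^2}^2-\|w_-\|_{L^2}^2$. Since $\ker\JJ=0$, there is $\mu>0$ such that $\langle\JJ w_+,w_+\rangle-\langle\JJ w_-,w_-\rangle\geq\mu\|w\|_{H^1}^2$. After integrating by parts the term with $a_2$, we find for small $r$ that
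\[
\dot E\leq\big(-2\mu+O(r)\big)\|w\|_{H^1}^2\leq-\mu|E|.
\]
If $E$ were positive at some time, it would grow exponentially in the past. But $E$ is bounded, so $E\leq0$. The parabolic $L^2$--$L^\infty$ estimate now gives
\[
\|w(0)\|_{C^0}\leq C\|w(-1)\|_{L^2}\leq\sqrt2\,C\|w_-(-1)\|_{L^2}.
\]
Hence $u_-(-1)\mapsto u(0)$ is a well defined map from a subset of the negative eigenspace onto $\Wloc(\gamma)$, and it is Lipschitz for the $C^0$ norm. It is continuous with values in $\Omega$, because $\Wloc(\gamma)$ is compact.

Finally, two nearby loops of $\Wloc(\gamma)$ have $C^\infty$-close orbits up to time $m$. If we write one orbit as a normal graph over the other, the graph function solves a linear parabolic equation with uniformly bounded coefficients. By the maximum principle, $\phi^m$ is locally Lipschitz on $\Wloc(\gamma)$ for the Hausdorff distance.
\end{proof}

\section{Morse theory relative to a closed geodesic}\label{s:Morse}

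Let $A$ and $\zeta$ be as in Theorem~\ref{mt:annulus}. We identify $A$ with $\R/\Z\times[-1,1]$, with coordinates $(s,y)$, so that $\zeta=\{y=0\}$. Let $\ell<L(\zeta)$ be the larger of the two boundary lengths, and $b$ an upper bound for $\|\partial_s\|$ and $\|\partial_y\|$. We set
\[
\rho:=\frac{L(\zeta)-\ell}{4(\ell+b)},
\]
and we fix positive integers $p,q$ with $p/q<\rho$. In this section we work in the $q$-fold cover $A_q=\R/q\Z\times[-1,1]$, and $\Omega$ stands for $\Omega(A_q)$. The circle $\zeta_q=\{y=0\}\subset A_q$ is a simple closed geodesic of length $qL(\zeta)$.

\subsection{The sign pattern of a loop}
Let $\eta\in\Omega$ meet $\zeta_q$ in finitely many points. We define its \emph{sign pattern} $\sigma_\eta\in L^2(\R/q\Z)$ as follows: $\sigma_\eta(s)=1$ if $(s,0)$ lies in the component of $A_q\setminus\eta$ containing $\{y=-1\}$, and $\sigma_\eta(s)=-1$ if it lies in the other component. By dominated convergence, $\eta\mapsto\sigma_\eta$ is continuous on the set of such loops.

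Let $\Sigma_j$ be the set of step functions on $\R/q\Z$ with values $\pm1$ and at most $2j$ jumps. The number of jumps is always even. If $\#(\eta\cap\zeta_q)\leq2j$, then $\sigma_\eta\in\Sigma_j$.

Let $V\subset L^2(\R/q\Z)$ be the space of real trigonometric polynomials of degree at most $p$, and $\Pi$ the orthogonal projection onto $V$. The unit sphere $S\subset V$ has dimension $2p$. The first assertion of the next lemma is the Sturm--Hurwitz theorem.

\begin{Lemma}\label{l:SH}
We have $\Pi\sigma\neq0$ for all $\sigma\in\Sigma_p$. The continuous map
\[
\psi:\Sigma_p\to S,\qquad\psi(\sigma)=\Pi\sigma/\|\Pi\sigma\|_{L^2},
\]
depends smoothly on the positions of the jumps, and $\psi(\Sigma_{p-1})$ has measure zero.
\end{Lemma}

\begin{proof}
If $\sigma$ jumps at $s_1,\dots,s_{2j}$, with $0\leq j\leq p$, then $f(s):=\prod_i\sin(\pi(s-s_i)/q)$ belongs to $V$ and $\sigma f$ has constant sign. Thus $\langle\sigma,f\rangle\neq0$. The Fourier coefficients of $\sigma$ are smooth functions of the $s_i$. Hence $\psi(\Sigma_{p-1})$ is a finite union of smooth images of manifolds of dimension at most $2p-2$.
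\end{proof}

\subsection{A sphere of short loops}

\begin{Lemma}\label{l:sphere}
There is a continuous map $S\to\Omega$, $f\mapsto\eta_f$, such that for all $f\in S$
\[
\#(\eta_f\cap\zeta_q)\leq2p,\qquad\sigma_{\eta_f}=\operatorname{sign}(f),\qquad L(\eta_f)<L(\zeta_q).
\]
\end{Lemma}

\begin{proof}
Let $\chi:\R\to[-1,1]$ be a smooth, odd, non-decreasing function that vanishes only at $0$ and equals $1$ on $[1,\infty)$. For a small $\epsilon>0$, we define $\eta_f$ to be the graph of $u_f:=(1-\epsilon)\chi(f/\epsilon)$. The first two properties hold because $f$ has at most $2p$ zeros.

Let $\ell_\epsilon$ be the larger of the lengths of the circles $\{y=\pm(1-\epsilon)\}$ in $A$, so that $\ell_\epsilon\to\ell$ as $\epsilon\to0$. The set $\{|f|>\epsilon\}$ is either the whole circle or a union of at most $4p$ arcs. Over such an arc $I$, the loop $\eta_f$ runs along a lift of one of these two circles, and has length at most $\ell_\epsilon(|I|+1)$.

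Let $m_\epsilon$ be the supremum over $f\in S$ of the measure of $\{|f|\leq\epsilon\}$. Since $S$ is compact and each $f\in S$ has finitely many zeros, $m_\epsilon\to0$ as $\epsilon\to0$. A non-constant $f$ has at most $2p$ critical points, so the total variation of $u_f$ is at most $4p$. The part of $\eta_f$ over $\{|f|\leq\epsilon\}$ therefore has length at most $b\,m_\epsilon+4pb$. Altogether,
\[
L(\eta_f)\leq\ell_\epsilon(q+4p)+4pb+b\,m_\epsilon.
\]
As $\epsilon\to0$, the right-hand side tends to $q\ell+4p(\ell+b)$, which is smaller than $qL(\zeta)$ because $p/q<\rho$.
\end{proof}

We fix a number $\Lambda$ such that
\[
\max_{f\in S}L(\eta_f)<\Lambda<L(\zeta_q).
\]
We call \emph{admissible} a metric on $A_q$ that agrees with the lifted metric $g$ near $\zeta_q\cup\partial A_q$ and for which all the $\eta_f$ have length less than $\Lambda$. For such a metric $h$, we set
\[
\KK_h:=\big\{\eta\in\Omega\ \big|\ \#(\eta\cap\zeta_q)=2p,\ L_h(\eta)\leq\Lambda\big\},
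\]
and denote by $\Gamma_h$ the set of closed geodesics of $h$ in $\KK_h$.

\begin{Lemma}\label{l:closed}
Let $h_n\to h$ be a smoothly convergent sequence of admissible metrics with admissible limit. If $\eta_n\in\KK_{h_n}$ converges smoothly to a closed geodesic $\gamma$ of $h$, then $\gamma\in\Gamma_h$. Any sequence $\gamma_n\in\Gamma_{h_n}$ has a subsequence converging to an element of $\Gamma_h$. In particular, $\Gamma_h$ is compact.
\end{Lemma}

\begin{proof}
The geodesic $\gamma$ is simple and meets $\zeta_q$, so it is not a boundary component and belongs to $\Omega$. It differs from $\zeta_q$ because $L_h(\gamma)\leq\Lambda$. Hence it is transverse to $\zeta_q$, and has as many intersections with it as the nearby loops $\eta_n$. The second assertion follows, since closed geodesics of bounded length subconverge.
\end{proof}

\subsection{The non-degenerate case}
In this subsection, $h$ is an admissible metric such that all elements of $\Gamma_h$ are non-degenerate. Then $\Gamma_h$ is finite. We write $L$ and $\phi^t$ for the length and the flow of $h$. For each $\gamma\in\Gamma_h$, we take the neighborhood $\UU$ of Section~\ref{ss:unstable} so small that all its loops cross $\zeta_q$ transversely in $2p$ points.

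\begin{Lemma}\label{l:broken}
Let $\eta_n$ be a convergent sequence in $\Omega$, and let $t_n\to\infty$ be such that $\phi^t(\eta_n)\in\KK_h$ for all $t\in[0,t_n]$. Then a subsequence of $\phi^{t_n}(\eta_n)$ converges to an element of $W(\gamma)$, for some $\gamma\in\Gamma_h$.
\end{Lemma}

\begin{proof}
We pass to subsequences without mention. Let $\eta:=\lim\eta_n$. By Theorem~\ref{t:csf}(i,ii) and a diagonal argument, there are times $s_n\leq t_n$ such that $\phi^{s_n}(\eta_n)$ converges to a closed geodesic $\gamma$, which is a limit point of the orbit of $\eta$. By Lemma~\ref{l:closed}, $\gamma\in\Gamma_h$. Let $r_n\in[s_n,t_n]$ be the largest time such that $\phi^{[s_n,r_n]}(\eta_n)$ is contained in the neighborhood $\UU$ of $\gamma$.

If $r_n-s_n$ is bounded, then $\phi^{r_n}(\eta_n)\to\gamma$. This forces $r_n=t_n$ for large $n$, and we are done. Otherwise, Lemma~\ref{l:unstable}(i) gives $\phi^{r_n}(\eta_n)\to\eta'\in\Wloc(\gamma)$. If $t_n-r_n$ is bounded, then $\phi^{t_n}(\eta_n)$ converges to an element of $W(\gamma)$, and we are done again.

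In the remaining case, $t_n-r_n\to\infty$ and $\eta'$ lies on the boundary of $\UU$. Thus $\eta'$ is not a closed geodesic, and $L(\eta')\leq L(\gamma)$. We repeat the argument with the loops $\phi^{r_n}(\eta_n)$ and the times $t_n-r_n$. The next closed geodesic is a limit point of the orbit of $\eta'$, so it is strictly shorter than $\gamma$. Since $\Gamma_h$ is finite, the process stops.
\end{proof}

\begin{Prop}\label{p:high_index}
The set $\Gamma_h$ contains a closed geodesic of index at least $2p$.
\end{Prop}

\begin{proof}
By Theorem~\ref{t:csf}(iii), each loop $\phi^t(\eta_f)$ meets $\zeta_q$ in at most $2p$ points. We thus have a homotopy
\[
\Psi_t:S\to S,\qquad\Psi_t(f)=\psi\big(\sigma_{\phi^t(\eta_f)}\big).
\]
Since $\langle\Pi\operatorname{sign}(f),f\rangle=\int|f|>0$, we have $\Psi_0(f)\neq-f$ for all $f$. Hence $\Psi_0$ is homotopic to the identity, and every $\Psi_t$ is surjective.

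Suppose by contradiction that all the elements of $\Gamma_h$, if any, have index less than $2p$. Let $W^*$ be the set of loops in $\bigcup_{\gamma\in\Gamma_h}W(\gamma)$ that cross $\zeta_q$ transversely in exactly $2p$ points. In a small neighborhood in $\Omega$ of such a loop, the $2p$ intersection points are Lipschitz functions of the loop for the Hausdorff distance. By Lemmas~\ref{l:unstable}(ii) and~\ref{l:SH}, the set
\[
Z:=\psi(\Sigma_{p-1})\cup\big\{\psi(\sigma_\eta)\ \big|\ \eta\in W^*\big\}
\]
has measure zero in the $2p$-dimensional sphere $S$. We fix $e\in S\setminus Z$.

For each integer $n\geq1$, choose $f_n\in S$ with $\Psi_n(f_n)=e$. Since $e\notin\psi(\Sigma_{p-1})$, the loop $\phi^n(\eta_{f_n})$ meets $\zeta_q$ in at least $2p$ points. By monotonicity, $\phi^t(\eta_{f_n})\in\KK_h$ for all $t\in[0,n]$. We may assume that $f_n$ converges. By Lemma~\ref{l:broken}, a subsequence of $\phi^n(\eta_{f_n})$ converges to a loop $\eta=\phi^m(\eta_0)$, with $m\geq1$ and $\eta_0\in\Wloc(\gamma)$ for some $\gamma\in\Gamma_h$.

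The loop $\eta_0$ meets $\zeta_q$ in $2p$ points, so $\eta$ meets it in at most $2p$ points. By continuity, $\psi(\sigma_\eta)=e$, and therefore $\sigma_\eta$ has exactly $2p$ jumps. In particular, there are $2p$ cyclically ordered points of $\zeta_q$ lying alternately on the two sides of $\eta$. The same points show that $\phi^t(\eta)$ meets $\zeta_q$ at least $2p$ times for small $t>0$. By Theorem~\ref{t:csf}(iii) applied to $\eta_0$, the loop $\eta$ is transverse to $\zeta_q$. Hence $\eta\in W^*$ and $e\in Z$, a contradiction.
\end{proof}

\subsection{The general case}
We remove the non-degeneracy assumption with a local version of the bumpy metric theorem.

\begin{Lemma}\label{l:bumpy}
There is a sequence of admissible metrics $h_n$ converging smoothly to $g$ such that all elements of $\Gamma_{h_n}$ are non-degenerate.
\end{Lemma}

\begin{proof}
We use metrics $e^{2\varphi}g$, with $\varphi$ compactly supported in $\interior(A_q)\setminus\zeta_q$. They are admissible when $\varphi$ is small. Let $\gamma\in\Gamma_g$ have unit normal $\nu$. For a small $u\in C^{2,1/2}(\gamma)$, let $F(u,\varphi)\in C^{0,1/2}(\gamma)$ be the geodesic curvature of the normal graph of $u$ with respect to $e^{2\varphi}g$. The differential of $F$ at the origin is $(u,\varphi)\mapsto-\JJ u-\partial_\nu\varphi$.

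The operator $\JJ$ is Fredholm of index zero, with cokernel $\ker\JJ$. A non-zero $w\in\ker\JJ$ has isolated zeros. Since $\gamma$ is embedded and transverse to $\zeta_q$, there is a function $\varphi$ as above with $\int_\gamma w\,\partial_\nu\varphi\neq0$. So the differential is surjective already when $\varphi$ ranges over a suitable finite dimensional space.

Surjectivity is an open condition and $\Gamma_g$ is compact, so one finite dimensional space $\FF$ works for all $\gamma\in\Gamma_g$. Near $\Gamma_g\times\{0\}$, the pairs consisting of a function $\varphi\in\FF$ and a closed geodesic of $e^{2\varphi}g$ thus form a smooth manifold of dimension $\dim\FF$. By Sard's theorem, almost every $\varphi$ is a regular value of its projection to $\FF$. For such $\varphi$, the corresponding closed geodesics are non-degenerate. By Lemma~\ref{l:closed}, they include all of $\Gamma_{e^{2\varphi}g}$ when $\varphi$ is small.
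\end{proof}

\begin{proof}[Proof of Theorem~\ref{mt:annulus}]
Let $h_n$ be given by Lemma~\ref{l:bumpy}. Proposition~\ref{p:high_index} provides $\gamma_n\in\Gamma_{h_n}$ with $\ind(\gamma_n)\geq2p$. By Lemmas~\ref{l:closed} and~\ref{l:index}(i), a subsequence converges to some $\gamma\in\Gamma_g$ with $\ind(\gamma)\geq2p-1$. Its projection to $A$, suitably oriented, is the desired $\gamma_{p,q}$.
\end{proof}

\section{Geodesic webs}\label{s:webs}

In this section, $(M,g)$ is a closed orientable surface of positive genus with conjugate points. We denote by $X$ its universal cover. For each non-trivial deck transformation $\theta$, the quotient $N_\theta:=X/\langle\theta\rangle$ is a complete cylinder covering $M$.

\subsection{From conjugate points to webs}

\begin{Definition}
A \emph{web} in a complete Riemannian surface is a non-empty connected set $B$ that is the union of finitely many compact geodesic segments, called \emph{strands}, with the following property: at each endpoint of each strand, some strand (possibly the same one) passes transversely to it at an interior value of its parameter.
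\end{Definition}

Every point of a web is an interior point of some strand. Moreover,
\begin{equation}\label{e:cross}
\parbox{0.8\textwidth}{every complete geodesic that meets a web crosses one of its strands transversely at an interior point.}
\end{equation}
Indeed, the geodesic meets some strand at an interior point. If it is tangent there, it contains the whole strand, and crosses another one at an endpoint of the first.

\begin{Prop}\label{p:web}
There is a non-trivial deck transformation $\theta$ such that $N_\theta$ contains a web carrying a non-contractible loop.
\end{Prop}

\begin{proof}
The unit vectors whose geodesic has a pair of conjugate points at positive times form a non-empty open set. By Poincar\'e recurrence, this set contains a recurrent vector. Let $c:\R\to X$ be a lift of its geodesic. By recurrence, there is $T>0$ such that $(0,T)$ contains three disjoint compact intervals whose endpoints are conjugate along $c$. By Sturm's separation theorem, every non-zero normal Jacobi field along $c$ has at least three zeros in $(0,T)$, and they are simple.

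We claim that any geodesic $c_1$ with $\dot c_1(0)$ close enough to $\dot c(0)$ is either a small time shift of $c$, or crosses $c$ transversely at three points
\begin{equation}\label{e:three}
c(s_i)=c_1(s_i'),\qquad0<s_1<s_2<s_3<T,\quad0<s_1'<s_2'<s_3'.
\end{equation}
This is essentially an observation of Bangert \cite[Lemma~2]{Ban93}. In Fermi coordinates along $c|_{[0,T]}$, the geodesic $c_1$ is the graph of a small function $u$. This function solves a second order equation whose linearization at $0$ is the Jacobi equation. If $u\not\equiv0$, then $u/|(u(0),u'(0))|$ is $C^1$-close to a Jacobi field with initial data of norm one. The claim follows because these Jacobi fields form a compact family.

We first construct a web $B_0$ in $X/\langle\theta_0\rangle$, for a possibly trivial deck transformation $\theta_0$. A bar denotes the projection to this quotient.

Assume that the projection of $c$ to $M$ is not periodic. By recurrence, there are $\tau>T$ arbitrarily large and a deck transformation $\theta_0$ such that the claim applies to $c_1:=\theta_0^{-1}c(\tau+\cdot)$. This geodesic is not a small time shift of $c$, so \eqref{e:three} holds. Then $\bar c$ has transverse self-intersections $\bar c(s_i)=\bar c(\tau+s_i')$ for $i=1,2$. Since $s_1<s_2<\tau+s_1'<\tau+s_2'$, the single strand $\bar c|_{[s_1,\tau+s_2']}$ is a web $B_0$.

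Assume instead that $c(\tau+\cdot)=\theta_0c$ for some $\tau>0$ and some $\theta_0$. We choose any $c_1$ satisfying \eqref{e:three}. The two strands $\bar c_1|_{[s_1',s_3']}$ and $\bar c|_{[s_2-\tau,s_2+\tau]}$ form a web $B_0$.

In both cases, $B_0$ carries a loop representing $\theta_0$. If $\theta_0$ is non-trivial, we are done. Otherwise $B_0$ is a compact subset of $X$, and we can choose a deck transformation $\theta$ such that $\theta B_0\cap B_0=\varnothing$. Let $\kappa$ be a shortest segment from $B_0$ to $\theta B_0$. Each endpoint of $\kappa$ is an interior point of a strand of $B_0$ or of $\theta B_0$, and $\kappa$ is orthogonal to that strand. The projection of $B_0\cup\kappa$ to $N_\theta$ is therefore a web, and it carries a loop representing $\theta$.
\end{proof}

\subsection{From webs to annuli}
Let $B\subset N:=N_\theta$ be the web of Proposition~\ref{p:web}. It separates the two ends of $N$. We denote by $U_-$ and $U_+$ the components of $N\setminus B$ that contain these ends, and by $\ell_\pm>0$ the infimum of the lengths of the non-contractible loops in $U_\pm$.

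\begin{Lemma}\label{l:wells}
Each $U_\pm$ contains a non-contractible simple closed geodesic $\alpha_\pm$ of length $\ell_\pm$. Moreover, there is $\epsilon>0$ such that every non-contractible loop in $U_\pm$ at distance less than $\epsilon$ from $B$ has length at least $\ell_\pm+\epsilon$.
\end{Lemma}

\begin{proof}
Each $z\in B$ is the center of a small strongly convex ball that meets $B$ in finitely many radii, two of which are opposite. The complement of $B$ in this ball consists of open sectors of angle at most $\pi$. Each sector is the intersection of two open half-balls, and hence is convex. Since $B$ is compact, there is $r>0$ such that every arc of length less than $r$ in $N\setminus B$ lies in a convex subset of $N\setminus B$. Such an arc is homotopic in $N\setminus B$, with fixed endpoints, to a minimizing segment.

We treat $U_+$, the other case being the same. Let $\eta_n:\R/\Z\to U_+$ be non-contractible loops with constant speed that stay in a compact subset of $N$ and satisfy $L(\eta_n)\to\ell_+$. We claim that a subsequence converges uniformly to a closed geodesic of length $\ell_+$ contained in $U_+$.

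A subsequence converges to a non-contractible $\ell_+$-Lipschitz loop $\eta$. Let $0<t-s<r/\ell_+$. For large $n$, replacing $\eta_n|_{[s,t]}$ with a minimizing segment gives a non-contractible loop in $U_+$. Thus
\[
(1-(t-s))\,L(\eta_n)+d(\eta_n(s),\eta_n(t))\geq\ell_+.
\]
In the limit we find $d(\eta(s),\eta(t))\geq\ell_+(t-s)$, so $\eta$ is a closed geodesic of length $\ell_+$. Being a uniform limit of loops disjoint from $B$, it cannot cross a strand transversely at an interior point. By \eqref{e:cross}, $\eta$ is disjoint from $B$, and so it lies in $U_+$. This proves the claim.

If no suitable $\epsilon$ existed, there would be a sequence $\eta_n$ as above with $d(\eta_n,B)\to0$; it would stay in a compact set because its lengths are bounded. This contradicts the claim.

It remains to find $\alpha_+$. If $M$ has genus at least two, then $N$ is bi-Lipschitz to a hyperbolic cylinder with two funnels. Non-contractible loops of bounded length stay in a compact subset of $N$, and the claim provides a loop $\alpha_+\subset U_+$ of length $\ell_+$. If $M$ is a torus, its fundamental group acts cocompactly on $N$ by isometries. Then $N$ contains a shortest non-contractible loop, and we take for $\alpha_+$ a translate of it that lies in $U_+$. In both cases $\alpha_+$ is a simple closed geodesic: a self-intersection would split it into two shorter loops in $U_+$, at least one of which would be non-contractible.
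\end{proof}

\begin{Prop}\label{p:annulus}
The compact annulus $A\subset N$ bounded by $\alpha_-$ and $\alpha_+$ contains in its interior a non-contractible simple closed geodesic $\zeta$ with $L(\zeta)>\max\{\ell_-,\ell_+\}$.
\end{Prop}

\begin{proof}
We may assume that $\ell_+\geq\ell_-$. Let $\eta_r\in\Omega(A)$, $r\in[-1,1]$, be a continuous path whose endpoints are so close to $\alpha_\pm$ that $\eta_{\pm1}\subset U_\pm$ and $L(\eta_{\pm1})<\ell_\pm+\epsilon$. The flow does not increase the length, so Lemma~\ref{l:wells} prevents the orbits of $\eta_{\pm1}$ from approaching $B$. Hence $\phi^t(\eta_{\pm1})\subset U_\pm$ for all $t\geq0$.

For each $t$, the path $r\mapsto\phi^t(\eta_r)$ has to leave $U_+$ as $r$ decreases. It therefore contains a loop in $U_+$ at distance less than $\epsilon$ from $B$. By Lemma~\ref{l:wells}, the compact set
\[
I_t:=\big\{r\in[-1,1]\ \big|\ L(\phi^t(\eta_r))\geq\ell_++\epsilon\big\}
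\]
is non-empty. These sets decrease with $t$, so they have a common point $r$. Theorem~\ref{t:csf}(ii), applied to $\eta_r$, gives a non-contractible simple closed geodesic $\zeta\subset A$ of length at least $\ell_++\epsilon$. It differs from $\alpha_\pm$, and so it cannot touch them.
\end{proof}

\section{Closed geodesics with conjugate points}\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{mt:growth}]
We apply Section~\ref{s:webs} to $M$, or to its orientation double cover if $M$ is not orientable. Proposition~\ref{p:annulus} gives an annulus $A$, contained in a covering space of $M$, and a closed geodesic $\zeta$ that satisfy the assumptions of Theorem~\ref{mt:annulus}. Let $\pi:A\to M$ be the restriction of the covering map. Since $A$ is compact, the fibers of $\pi$ have at most $D$ points, for some integer $D$.

Let $\xi$ be a primitive closed geodesic of $M$. The vector $\dot\xi(0)$ has at most $D$ lifts to $A$, and each lift determines a geodesic. Consequently, at most $D$ geometrically distinct closed geodesics of $A$ project onto $\xi$, and a primitive one covers $\xi$ at most $D$ times.

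Consider the closed geodesics $\gamma_{p,q}$ of Theorem~\ref{mt:annulus}. The ratio between the number of crossings with $\zeta$ and the winding number does not change under iteration. Hence different values of $p/q$ give geometrically distinct closed geodesics of $A$. For a fixed $q$, we obtain at least $(\rho q-1)/D$ geometrically distinct closed geodesics of $M$ that are homotopic to $\beta^q$, where $\beta:=\pi\circ\zeta$. This proves (ii).

Suppose that $\gamma_{p,q}$ is the $m$-th iterate of a closed geodesic of $A$. Then $m$ divides $q$. It also divides $p$, because a closed geodesic transverse to $\zeta$ crosses it an even number of times. So $\gamma_{p,q}$ is primitive when $p$ and $q$ are coprime. In that case, $\pi\circ\gamma_{p,q}$ is an iterate of order at most $D$ of a primitive closed geodesic $\xi_{p,q}$ of $M$. By Lemma~\ref{l:index}(ii),
\[
L(\xi_{p,q})<qL(\zeta),\qquad\ind(\xi_{p,q})\geq\frac{2p-1}{D}-1.
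\]
Given a large $T$, consider the coprime pairs $(p,q)$ such that
\[
\frac{T}{2L(\zeta)}\leq q\leq\frac{T}{L(\zeta)},\qquad\frac{\rho q}{2}\leq p<\rho q.
\]
These are the primitive lattice points in the dilation by $T$ of a fixed trapezoid, so their number is asymptotic to a positive multiple of $T^2$. The corresponding $\xi_{p,q}$ have length at most $T$ and index bounded from below by a positive multiple of $T$. Each of them arises from at most $D$ pairs. This proves (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mt:detect}]
The implication (i)$\Rightarrow$(ii) is classical \cite[Lemma~2.1]{CS86}. Under (ii), all closed geodesics have index zero, and (iii) follows from Lemma~\ref{l:index}(iii). If $M$ has infinite fundamental group, the implication (iii)$\Rightarrow$(i) follows from Theorem~\ref{mt:growth} and Lemma~\ref{l:index}(iii).

If $M$ has finite fundamental group, we show that (iii) never holds. After passing to the universal cover, we may assume that $M=S^2$. The free loop space of $S^2$ has a non-zero $\Z_2$-homology class of degree $3$ relative to the constant loops \cite{Kli78}. By the bumpy metric theorem \cite{Ano82}, $g$ is a smooth limit of metrics $g_n$ whose closed geodesics are all non-degenerate. The min-max value of the energy of $g_n$ over this class is attained at a closed geodesic $\gamma_n$ of index $2$ or $3$. These values converge to the positive min-max value of $g$, so a subsequence of $\gamma_n$ converges to a closed geodesic $\gamma$ of $g$. By Lemma~\ref{l:index}(i,iii), $\gamma$ has conjugate points.
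\end{proof}

\end{document}
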